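# Aubin's equation beyond the properness range and an improved Moser–Trudinger–Onofri inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every polarized manifold, and for every smooth volume form, the Monge–Ampère equation of Aubin's continuity method is solvable for a set of positive parameters of density one. No stability is assumed, and at the parameters in question the energy functionals are unbounded from below. The proof rests on an asymptotically sharp improvement of the Moser–Trudinger–Onofri inequality for potentials whose mass is spread over many regions. As an application, we construct positive Kähler–Einstein metrics with cone angle larger than $2\pi$ along prescribed divisors.

## 1 Introduction

The purpose of this article is to solve the equation of the continuity method in a range where its energy functionals have no lower bound.

Let $M$ be a projective manifold of dimension $n$, let $L$ be an ample line bundle, and let $\omega\in c_1(L)$ be a Kähler form. For $f\in C^\infty(M)$ and $t>0$ consider

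$$\omega_\varphi^n=e^{f-t\varphi}\omega^n,\qquad \omega_\varphi:=\omega+dd^c\varphi>0. \tag{1}$$

Its solutions are twisted Kähler–Einstein metrics. When $L=-K_M$ and $f$ is the Ricci potential, this is Aubin's path [A2]. In that setting, properness and lower boundedness of the functionals of Ding, Mabuchi and Chen–Tian govern solvability for $t\le1$; see Rubinstein [R1] and the references there. For a general polarization, the reach of this approach is measured by the stability threshold $\delta(L)$. Write $E$ for the Monge–Ampère energy.

**Theorem 1.1.** [Z] *The Moser–Trudinger–Onofri inequality*
$$\log\int_M e^{-t\varphi}\omega^n\le -tE(\varphi)+A$$
*holds on the space of Kähler potentials if $t<\delta(L)$ and fails if $t>\delta(L)$. In the first case (1) is solvable.*

Past the threshold there need be no solution. On the blow-up of $\mathbb P^2$ at a point, Aubin's equation has none for $6/7<t\le1$ [Sz]. In dimension one, however, (1) is the mean field equation, and there is an existence theory for large $t$. It was begun by Struwe–Tarantello [ST] and Ding–Jost–Li–Wang [DJLW], and it culminates in the following result. Put
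$$V=L^n,\qquad N(t)=V\Big(\frac t{n+1}\Big)^n.$$

**Theorem 1.2.** [Dj] *If $n=1$, then (1) is solvable whenever $N(t)$ is not an integer.*

To our knowledge, no general existence theorem for large $t$ is available in higher dimensions. From now on $n\ge2$. Our three main results hold with constants $C$ and $k_0$ that depend only on $(M,L,\omega)$.

**Theorem 1.3.** *Let $f\in C^\infty(M)$ and let $k\ge k_0$ be an integer. Then (1) has a smooth solution for almost every $t>0$ satisfying*
$$k<N(t)<k+1-Ck^{-1/n!}. \tag{2}$$
*In particular, the set of $t\le T$ for which (1) has no solution has measure $O(\log T)$ if $n=2$, and $O(T^{1-1/(n-1)!})$ if $n\ge3$.*

The twisting form may be replaced by a divisor with negative coefficient. For curves this is the setting of [BDM].

**Theorem 1.4.** *Assume that $c_1(M)=\lambda c_1(L)$ with $\lambda\in\mathbb R$. Let $D\in|dL|$ be any smooth divisor, with $d>\lambda$, and put $\beta(t)=1+(t-\lambda)/d$. Let $k\geq k_0$. For almost every $t>\max\{\lambda,0\}$ satisfying (2) and $k<(2-\beta(t))N(t)$, there is a positive current $\omega_\varphi$ with continuous potential, smooth and Kähler on $M\setminus D$, such that*
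$$\operatorname{Ric}\omega_\varphi=t\,\omega_\varphi+(1-\beta(t))[D].$$

This is a Kähler–Einstein metric with cone angle $2\pi\beta(t)>2\pi$, in the sense of currents. For example, suppose that $d^{-1}\ll a_d\ll d^{-n/(n+1)}$. Then every smooth hypersurface of degree $d$ in $\mathbb P^n$ carries such a metric for a proportion $1-o(1)$ of the values $\beta\in(1,1+a_d)$, as $d\to\infty$.

On a Riemann surface, the constant in the Moser–Trudinger–Onofri inequality improves when $e^{-t\varphi}$ has mass in several separate regions [A1, CL]. The proof localizes the Dirichlet integral by cut-off functions, which do not preserve plurisubharmonicity. The main step in this article is a counterpart in all dimensions.

**Theorem 1.5.** *Let $k\ge k_0$, and let $t>0$ satisfy $N(t)<k+1-Ck^{-1/n!}$. There is a dense Zariski open set $\mathcal U\subset M^k$ of tuples of distinct points with the following property. For every $(p_1,\dots,p_k)\in\mathcal U$ and every further point $p_0$, there are neighborhoods $U_i$ of $p_i$ and a constant $A$ such that*
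$$\min_{0\le i\le k}\ \log\int_{U_i}e^{-t\varphi}\omega^n\le -tE(\varphi)+A \tag{3}$$
*for all bounded $\omega$-plurisubharmonic functions $\varphi$.*

The inequality fails at every configuration when $N(t)>k+1$ (Remark 2.4). For the application it is essential that the loss in $N(t)$ is less than one, and that $p_0$ is arbitrary.

To prove Theorem 1.5 we pass to sections of $lL$, as in [RTZ, Z], and distribute a basis among the points according to its jets. An estimate for Seshadri constants shows that the sections left over amount to a bounded number of points. This is still too large a loss. We remove it by showing that the leftover sections have almost isotropic singularities at most of the points. That in turn follows by degenerating the points into copies of one rigid configuration in $\mathbb C^n$.

Theorems 1.3 and 1.4 then follow by a min-max argument over the space of formal barycenters, in the manner of [BC, DM, Dj], combined with Struwe's monotonicity method [St, J]. We need no description of the low sublevel sets, since the relevant homology class can be detected near a single general configuration. The Ricci iteration of [R2] takes the place of a gradient flow.

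The article is organized as follows. Section 2 treats the energy functionals, and Section 3 contains the algebraic estimates. Theorem 1.5 is proved in Section 4, and the existence theorems in Section 5. The rigid configuration is constructed in the Appendix.

**Setup and notation.** We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and fix a Hermitian metric on $L$ with curvature $\omega$. For a bounded $\omega$-plurisubharmonic ($\omega$-psh) function $\varphi$, put
$$E(\varphi)=\frac1{(n+1)V}\sum_{j=0}^n\int_M\varphi\,\omega_\varphi^j\wedge\omega^{n-j}.$$
This functional is increasing and concave, with differential $V^{-1}\omega_\varphi^n$. The largest $\omega$-psh minorant of $u$ is denoted by $P(u)$. The relative entropy of two probability measures is denoted by $\operatorname{Ent}(\cdot|\cdot)$. "Very general" means outside a countable union of proper subvarieties. The constants $c_0,C_1,C_2,\dots$ depend only on $(M,L)$, and $k$ is always assumed large.

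## 2 Energy functionals on functions and on measures

We treat the two existence theorems together, by choosing a function $\psi$ and a probability measure $\nu$.

- For Theorem 1.3, take $\psi=0$, $\nu$ proportional to $e^f\omega^n$, and $\beta\equiv1$.
- For Theorem 1.4, write $D=\operatorname{div}s_D$ and $\operatorname{Ric}\omega=\lambda\omega+dd^cf$. Take $\psi=d^{-1}\log|s_D|^2$ and $\nu$ proportional to $e^{f-\lambda\psi}\omega^n$, and consider only $t>\lambda$.

In both cases $\nu$ has an $L^p$ density for some $p>1$, and $e^{t\psi}\nu$ has a continuous density. For $u\in C^0(M)$ define
$$\mu_t(u)=\frac{e^{-t(u-\psi)}\nu}{\int_M e^{-t(u-\psi)}\nu},\qquad F_t(u)=-E(P(u))-\frac1t\log\int_Me^{-t(u-\psi)}\nu .$$
Thus $F_t$ extends the Ding functional to all continuous functions. It is nonincreasing in $t$ by Hölder's inequality. Up to adding a constant to $\varphi$, both theorems ask for a solution of
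$$V^{-1}\omega_\varphi^n=\mu_t(\varphi). \tag{4}$$

Let $\mathcal P$ be the convex set of probability measures with density in $L^2(\omega^n)$, with the $L^2$ topology. By Kołodziej [K1, K2], each $\mu\in\mathcal P$ equals $V^{-1}\omega_{\varphi_\mu}^n$ for a unique continuous $\omega$-psh function with $\sup\varphi_\mu=0$. Moreover, $\mu\mapsto\varphi_\mu$ is continuous into $C^0(M)$. Set
$$\begin{aligned}G_t(\mu,u)&=-E(P(u))+\int_M(u-\psi)\,\mu+\frac1t\operatorname{Ent}(\mu|\nu)\\&=F_t(u)+\frac1t\operatorname{Ent}\big(\mu|\mu_t(u)\big).\end{aligned} \tag{5}$$
This is convex in each variable. Since $P(u)\le u$ and $E$ is concave, the minimum in $u$ is attained at $\varphi_\mu$. The twisted K-energy and the Ricci iteration are
$$\mathcal M_t(\mu)=G_t(\mu,\varphi_\mu),\qquad \mathcal R_t(\mu)=\mu_t(\varphi_\mu).$$
Both are continuous on $\mathcal P$. Formula (5) is a form of the Ding–Tian identity relating the two functionals (see [R1, B]). It gives
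$$F_t(\varphi_\mu)\le\mathcal M_t(\mu),\qquad \mathcal M_t(\mu_t(u))\le F_t(u). \tag{6}$$

**Lemma 2.1.** *For $\mu\in\mathcal P$ and $0\le s\le1$,*
$$\mathcal M_t\big((1-s)\mu+s\mathcal R_t\mu\big)\le\mathcal M_t(\mu)-\frac st\operatorname{Ent}(\mu|\mathcal R_t\mu).$$

*Proof.* The convex function $G_t(\cdot,\varphi_\mu)$ bounds $\mathcal M_t$ from above. Its value at $\mu$ is $\mathcal M_t(\mu)$. By (5), its value at $\mathcal R_t\mu$ is smaller by $t^{-1}\operatorname{Ent}(\mu|\mathcal R_t\mu)$. ∎

**Lemma 2.2.** *Suppose that $\mu_j\in\mathcal P$, that $\operatorname{Ent}(\mu_j|\nu)$ is bounded, and that $\operatorname{Ent}(\mu_j|\mathcal R_t\mu_j)\to0$. Then (4) has a continuous solution. It is a smooth Kähler potential on $M$ in the first case, and on $M\setminus D$ in the second.*

*Proof.* Sets of measures of bounded entropy are compact in the strong topology [BBEGZ, Theorem 2.17]. So along a subsequence, $\varphi_{\mu_j}$ converges in $L^1$ to a potential $\varphi$ of finite energy, and $\mu_j\to V^{-1}\omega_\varphi^n$ weakly.

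All Lelong numbers of $\varphi$ vanish. Hence $e^{-t\varphi}\in L^2$, and $e^{-t\varphi_{\mu_j}}\to e^{-t\varphi}$ in $L^1$ by [DK]. By Pinsker's inequality, $\mu_j-\mathcal R_t\mu_j\to0$ in total variation. Thus $\varphi$ solves (4), and it is continuous by [K1]. The Laplacian estimate [BBEGZ, Theorem B.1] and elliptic regularity give the last assertion. ∎

Let $\mathcal B_k$ be the space of probability measures supported on at most $k$ points of $M$, with the weak topology. For small $\rho>0$, $x\in M$ and $\sigma\in\mathcal B_k$, put
$$w_x=\big(\rho^2+\operatorname{dist}(x,\cdot)^2\big)^{-(n+1)},\qquad Z_t(x)=\int_Mw_x\,e^{t\psi}\nu,$$
$$u_{\sigma,t}=-\frac1t\log\int_M\frac{w_x}{Z_t(x)}\,d\sigma(x).$$
The function $u_{\sigma,t}\in C^0(M)$ depends continuously on $(\sigma,t)$.

**Lemma 2.3.** *Let $I$ be a compact interval on which $k<(2-\beta(t))N(t)$. As $\rho\to0$, we have $F_t(u_{\sigma,t})\to-\infty$ and $\mu_t(u_{\sigma,t})\to\sigma$ weakly, uniformly on $\mathcal B_k\times I$.*

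*Proof.* In the second case $D$ is smooth, so $|s_D|$ is at least a fixed multiple of $\rho$ on a fixed proportion of every ball of radius $\rho$. Hence in both cases $Z_t(x)\ge c\rho^{2\beta-4}$ with $c>0$. This tends to infinity, because $\beta<2$ on $I$. Since $w_x$ stays bounded away from $x$, the convergence of the measures follows.

Put $\kappa=(n+1)/t$. In coordinates $z$ centered at $x$, let
$$g_x=\kappa\,\chi(z)\log(\rho^2+|z|^2)\le0,$$
where $\chi$ is a cut-off function supported in $\{|z|<1/2\}$. The coordinates and cut-offs may be chosen with bounds independent of $x$. As $k$ is large, $\kappa$ is small, so $g_x$ is $\omega$-psh. Rescaling $z$ by $\rho$ gives
$$\frac{dE(g_x)}{d\log\rho^2}=\frac\kappa V\int_M\frac{\chi\rho^2}{\rho^2+|z|^2}\,\omega_{g_x}^n\ \longrightarrow\ \frac{\kappa^{n+1}}V\int_{\mathbb C^n}\frac{(dd^c\log(1+|z|^2))^n}{1+|z|^2}=\frac1{tN(t)} .$$
Therefore $tE(g_x)=-(N(t)^{-1}+o(1))\log\rho^{-2}$.

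The map $\varphi\mapsto P(\min\{\varphi,\varphi'\})$ does not increase the distance $d_1$, and $d_1$ between two ordered potentials is the difference of their energies [Da, Chapter 3]. Applying this repeatedly to the pairs $(g_{x_i},0)$ gives
$$E\big(P(\min_ig_{x_i})\big)\ge\sum_iE(g_{x_i}). \tag{7}$$
If $\sigma$ is supported on $x_1,\dots,x_k$, then
$$u_{\sigma,t}\ge\min_ig_{x_i}+\frac{2-\beta}t\log\rho^{-2}-O(1),\qquad \int_Me^{-t(u_{\sigma,t}-\psi)}\nu=1 .$$
Hence $tF_t(u_{\sigma,t})\le\big(k/N(t)-(2-\beta)+o(1)\big)\log\rho^{-2}$. ∎

**Remark 2.4.** Take $\varphi=P(\min_{0\le i\le k}g_{p_i})$. The left side of (3) is at least $\log\rho^{-2}-O(1)$. By (7), the right side is at most $((k+1)/N(t)+o(1))\log\rho^{-2}$. So (3) is false when $N(t)>k+1$.

## 3 Seshadri constants and multiplicities at general points

The Seshadri constant $\epsilon(p_1,\dots,p_j)$ is the infimum of $L\cdot Y/\sum_i\operatorname{mult}_{p_i}Y$ over irreducible curves $Y$. Equivalently, it is the largest $\epsilon$ for which $L-\epsilon\sum\Theta_i$ is nef on the blow-up of the points, where the $\Theta_i$ are the exceptional divisors. Let $\epsilon_j$ be its value at very general points.

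At the $q^nV$ points of a transverse intersection of $n$ members of $|qL|$, the Seshadri constant is $1/q$. By semicontinuity and ampleness, there is $c_0>0$ such that
$$\epsilon_j\ge c_0j^{-1/n}\ \text{ for all }j,\qquad \epsilon(p)\ge c_0\ \text{ for all }p\in M.$$
Intersecting with $(L-\epsilon_j\sum\Theta_i)^{n-1}$ shows that, at very general points, every nonzero $s\in H^0(lL)$ satisfies
$$\sum_{i=1}^j\operatorname{mult}_{p_i}s\le lV\epsilon_j^{1-n}. \tag{8}$$

The next lemma uses the differentiation method of Ein–Küchle–Lazarsfeld [EKL], which Küchle [Ku] applied to several points. For very general points alone, the optimal equality $\epsilon_j=(V/j)^{1/n}$ for large $j$ is the subject of the recent preprints [O1, O2]. We do not use it, and we must allow one arbitrary point.

**Lemma 3.1.** *There is $C_1>0$ such that, for very general $p_1,\dots,p_k$ and every further point $p_0$,*
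$$\epsilon(p_0,\dots,p_k)\ge\epsilon:=\Big(\frac V{k+1+C_1}\Big)^{1/n}.$$

*Proof.* Put $B=2Vc_0^{-n}$ and $C_1=2(B+1)^n$. Suppose that an irreducible curve $Y$, with multiplicities $m_i$ at the $p_i$, satisfies
$$L\cdot Y<\epsilon\sum_{i=0}^km_i. \tag{9}$$
Let $j$ be the number of points among $p_1,\dots,p_k$ that lie on $Y$. For large $k$ we have $c_0\ge2\epsilon$, so $j\geq1$. Since $2L\cdot Y\ge c_0m_0+\epsilon_j\sum_{i\ge1}m_i$, we get $\epsilon_j<2\epsilon$. Apply (8) to these $j$ points. It shows that every nonzero section of $lL$ has multiplicity at most
$$\frac{lV\epsilon_j}{j\epsilon_j^n}\le lB\epsilon \tag{10}$$
at some point of $Y$.

The data $(p_0,\dots,p_k,Y)$ satisfying (9) form countably many algebraic families. If the lemma is false, one of them dominates $M^k$. We may then take $p_0$ and $Y$ to depend holomorphically on $(p_1,\dots,p_k)$ in a polydisc, with constant degree and multiplicities. After renumbering, $m_1>0$.

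We have $(k-1+2(B+1)^n)\epsilon^n<V$. So for large $l$, a dimension count gives a nonzero section $s$ of $lL$ with multiplicity at least $l(B+1)\epsilon$ at $p_0$ and $p_1$, and at least $l\epsilon$ at $p_2,\dots,p_k$. After shrinking the polydisc, $s$ depends holomorphically on the parameters.

Starting from a very general parameter, fix $p_2,\dots,p_k$ and let $p_1$ vary in a ball $\Delta$. The curves sweep out an irreducible analytic set $\mathcal Y\subset M\times\Delta$. By (10), the multiplicity $q$ of $s$ along $\mathcal Y$ is at most $lB\epsilon$.

The set $\mathcal Y$ contains the diagonal, so $\mathcal Y\to M$ is a submersion at a general point. At such a point the directions along $\Delta$ span the normal space of $\mathcal Y$. Hence some derivative $s'$ of $s$ of order $q$, taken in the $\Delta$ variables only, does not vanish identically on $\mathcal Y$.

Differentiation preserves the vanishing conditions at $p_2,\dots,p_k$. It lowers the multiplicities at $p_0$ and $p_1$ by at most $q$. So for general $p_1$, the section $s'$ has multiplicity at least $l\epsilon$ at all $k+1$ points and does not vanish on $Y$. Intersecting its divisor with $Y$ contradicts (9). ∎

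Suppose that $s$ vanishes to order at least $m$ at a point $p$. Let $\pi$ be the blow-up of $p$, with exceptional divisor $\Theta$. We measure the failure of isotropy by
$$\tau_p(s,m)=\frac1m\max_{x\in\Theta}\operatorname{mult}_x(\pi^*\operatorname{div}s-m\Theta).$$
This is upper semicontinuous in algebraic families, and also under locally uniform convergence of $s$. We control it by means of the following configuration, which is constructed in the Appendix.

**Proposition 3.2.** *There are a positive integer $R$ and a set $\Lambda$ of $R^n$ points of $\mathbb C^n$ with the following property. On the blow-up of $\mathbb P^n$ along $\Lambda$, with hyperplane class $H$, the class $\xi=RH-\sum_{a\in\Lambda}\Theta_a$ is nef, and $\xi^{\dim Y}\cdot Y\ge1$ for every proper subvariety $Y$.*

Note that $\xi^n=0$.

**Lemma 3.3.** *Let $Q\ne0$ be a polynomial of degree at most $q$ that vanishes to order at least $m$ along $\Lambda$. Put $\delta=q/m-R$. Then $\delta\ge0$, and*
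$$\min\{\tau_a(Q,m),1\}\le C_2\,\delta^{1/n!}\quad\text{for all }a\in\Lambda.$$

*Proof.* Regard $Q$ as a form of degree $q$. The effective $\mathbb Q$-divisor $S=m^{-1}\pi^*\operatorname{div}Q-\sum\Theta_a$ has class $\xi+\delta H$. Intersecting with $\xi^{n-1}$ gives $\delta\ge0$. We may assume that $\delta\le1$.

For $1\le p\le n+1$, let $b_p$ be the infimum of those $c>0$ for which $\{\operatorname{mult}S\ge c\}$ has codimension at least $p$. Then $0=b_1\le\dots\le b_{n+1}=\max\operatorname{mult}S$. If $b_{p+1}>b_p$, the set $\{\operatorname{mult}S\ge b_{p+1}\}$ has a component $Y$ of codimension $p$. Demailly's self-intersection inequality [De, Theorem 1.7] says that the class
$$\prod_{i=1}^p(\xi+\delta H+b_iu)-(b_{p+1}-b_p)^p[Y]$$
contains a closed positive current. Here $u$ is a Kähler class depending only on the ambient manifold.

Intersect with the nef class $\xi^{n-p}$, and use $\xi^n=0$ and $\xi^{n-p}\cdot Y\ge1$. This gives $(b_{p+1}-b_p)^p=O(\delta+b_p)$ as long as $b_p$ is bounded. By induction, $b_{p+1}=O(\delta^{1/p!})$. ∎

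**Proposition 3.4.** *Let $l,m$ be positive integers with $(m/l)^n\ge V/(k+2+C_1)$. For $(p_1,\dots,p_k)$ in a dense Zariski open set, every nonzero $s\in H^0(lL)$ with multiplicity at least $m$ at all the $p_i$ satisfies*
$$\sum_{i=1}^k\min\{\tau_{p_i}(s,m),1\}\le C_3\,k^{1-1/n!}. \tag{11}$$

*Proof.* The left side of (11) is upper semicontinuous and takes finitely many values, and $|lL|$ is projective. So the tuples of distinct points at which some section violates (11) form a Zariski closed set. Suppose that it contains every tuple.

Put $j=\lfloor k/R^n\rfloor$. Choose very general points $y_1,\dots,y_j$ and coordinates around each. Consider the configuration consisting of the points $y_i+\zeta a$, for $a\in\Lambda$ and $1\le i\le j$, together with fewer than $R^n$ other fixed points. Let $s_\zeta$ be a section of norm one that violates (11) there. Along a sequence $\zeta\to0$ we have $s_\zeta\to s_0\ne0$. Put $q_i=\operatorname{mult}_{y_i}s_0$.

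Divide the function $z\mapsto s_\zeta(y_i+\zeta z)$ by its largest Taylor coefficient of degree at most $q_i$. The modulus of this coefficient is at least a fixed multiple of $|\zeta|^{q_i}$. Hence a subsequence converges locally uniformly to a nonzero polynomial of degree at most $q_i$, which vanishes to order at least $m$ along $\Lambda$.

Lemma 3.3 applies with $\delta_i=q_i/m-R\geq0$. By (8), and by Lemma 3.1 for $j$ points,
$$\sum_{i=1}^j\delta_i\le(k+2+C_1)^{1/n}(j+1+C_1)^{1-1/n}-jR\le R(C_1+3).$$
By semicontinuity, the upper limit of the left side of (11) is at most $R^n\big(1+C_2\sum_i\delta_i^{1/n!}\big)$. By concavity this is $O(j^{1-1/n!})$. For a suitable $C_3$ we have a contradiction. ∎

## 4 The improved Moser–Trudinger–Onofri inequality

For $s\in W:=H^0(lL)$, put $\|s\|_\varphi^2=\int_M|s|^2e^{-l\varphi}\omega^n$. Let $h=\dim W$, and let $e_1(\varphi)\le\dots\le e_h(\varphi)$ be the eigenvalues of this Hermitian form relative to $\|\cdot\|_0^2$. We use the following consequence of Berndtsson's convexity theorem.

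**Proposition 4.1.** [Z, Proposition 4.2] *Let $0<\eta<1$. For all sufficiently large $l$, every Kähler potential with $\sup\varphi=0$ satisfies*
$$\frac1{lh}\sum_{j=1}^h\log e_j\big((1-\eta)\varphi\big)\le-E(\varphi).$$

For a quasi-plurisubharmonic function $v$, let $\operatorname{Arn}_p(v)$ be the infimum of those $c>0$ for which $e^{-v/c}$ is integrable near $p$. It is homogeneous in $v$, and subadditive by Hölder's inequality. The theorem of Demailly–Kollár [DK] says that if $v_j\to v$ in $L^1$ among $\omega$-psh functions and $c>\operatorname{Arn}_p(v)$, then $e^{-v_j/c}\to e^{-v/c}$ in $L^1$ on a neighborhood of $p$.

We now prove Theorem 1.5.

*Step 1: choice of parameters.* Let $x=Ck^{-1/n!}$, where $C$ will be fixed in Step 2 and $k_0$ is then taken so large that $x<1$. Define $t'>t$ by $N(t')=k+1-x$.

By Tian's estimate [T], there is $0<\alpha<t$ such that $\int_Me^{-\alpha\varphi}\omega^n$ is bounded on potentials with $\sup\varphi=0$. Define $t''$ by $1/t''=1/t'+1/l$. We have $t'(t-\alpha)/(t'-\alpha)<t$. So we may fix $\eta>0$ such that, for all large $l$,
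$$(1-\eta)t''>t,\qquad \frac{t''(t-\alpha)}{(1-\eta)t''-\alpha}\le t. \tag{12}$$

Let $\epsilon$ be as in Lemma 3.1. Fix $l_0>0$ with $l_0L-K_M$ ample, and put
$$m=\lfloor(l-l_0)\epsilon\rfloor-n+1,\qquad r=\binom{m+n-1}n,\qquad r'=h-(k+1)r.$$
Then $m/l\le\epsilon$. As $l\to\infty$, we have $m/l\to\epsilon$ and $r'/r\to C_1$. Fix $l$ so large that (12) and Proposition 4.1 hold, that $0<r'/r\le C_1+1/k$, and that $(m/l)^n\ge V/(k+2+C_1)$.

For points as in Lemma 3.1, the class $lL-K_M-(m+n-1)\sum\Theta_i$ is nef and big. By Kawamata–Viehweg vanishing, the jet map
$$W\longrightarrow\bigoplus_{i=0}^k\mathcal O_{p_i}/\mathfrak m_{p_i}^m \tag{13}$$
is onto.

The tuples $(p_1,\dots,p_k)$ for which surjectivity fails at some $p_0$ form a constructible set. This set misses the very general tuple, so it is not Zariski dense. Choose $\mathcal U$ in its complement, and such that Proposition 3.4 holds on $\mathcal U$ for the pair $(r'l,r'm)$. Fix $p_0,\dots,p_k$ as in the theorem.

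*Step 2: distributing a basis among the points.* Let $W_1\subset\dots\subset W_h=W$ be any complete flag. Choose coordinates and a trivialization of $L$ at each $p_i$. The components of (13) are the coefficients of $z^\gamma$ at $p_i$, for $|\gamma|<m$. Order them first by $i$, then by $|\gamma|$, and then lexicographically.

These functionals are linearly independent. Gaussian elimination therefore gives a basis of $\|\cdot\|_0$-unit vectors $s_j\in W_j$ with two properties:

- For each $(i,\gamma)$, exactly one basis vector has $(i,\gamma)$ as its first nonzero component.
- The remaining $r'$ basis vectors lie in the kernel of (13).

Let $S_i$ be the product of the $r$ basis vectors attached to $p_i$. Let $S'$ be the product of the remaining $r'$ vectors.

The initial monomial of $S_i$ at $p_i$ is
$$\prod_{|\gamma|<m}z^\gamma=(z_1\cdots z_n)^{r(m-1)/(n+1)}.$$
A diagonal rescaling of the coordinates degenerates $S_i$ to this monomial. Hence, by the semicontinuity theorem of [DK],
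$$\operatorname{Arn}_{p_i}\log|S_i|^2\le\frac{rm}{n+1}. \tag{14}$$

For $i\ge1$ put $\tau_i=\tau_{p_i}(S',r'm)$. We claim that
$$\operatorname{Arn}_{p_i}\log|S'|^2\le r'm\Big(\frac1n+\tau_i\Big). \tag{15}$$
Let $w$ be a divisorial valuation whose center contains $p_i$. Let $A(w)$ and $\tilde A(w)$ be its log discrepancies on $M$ and on the blow-up of $p_i$. Then
$$A(w)=\tilde A(w)+(n-1)w(\Theta_i)\ge n\,w(\Theta_i).$$
The center of $w$ on the blow-up meets $\Theta_i$. An effective $\mathbb Q$-divisor is log canonical at a smooth point where its multiplicity is at most one. So
$$w(\pi^*\operatorname{div}S'-r'm\Theta_i)\le r'm\tau_i\tilde A(w).$$
Together these give $w(S')\le r'm(1/n+\tau_i)A(w)$, which proves (15).

We now share $S'$ among the points at which $\tau_i$ is small. Put $\theta_0=0$. For $i\geq1$, choose $\theta_i$ proportional to $\max\{1-n(n+1)\tau_i,0\}$, with $\sum\theta_i=1$. Proposition 3.4 gives
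$$\theta_i\big(1+n(n+1)\tau_i\big)\le\big(k-n(n+1)C_3k^{1-1/n!}\big)^{-1}. \tag{16}$$
Set $h_i=r+\theta_ir'$, so that $\sum_{i=0}^k h_i=h$, and define the $\omega$-psh functions
$$v_i=\frac1{lh_i}\big(\log|S_i|^2+\theta_i\log|S'|^2\big).$$
From (14)–(16), with the convention $\tau_0=0$, we obtain
$$\begin{aligned}\operatorname{Arn}_{p_i}v_i&\le\frac\epsilon{n+1}\Big(1+\frac{\theta_ir'}{h_i}\cdot\frac{1+n(n+1)\tau_i}n\Big)\\&\le\frac\epsilon{n+1}\Big(1+\frac{C_1+C_4k^{-1/n!}}{nk}\Big).\end{aligned}$$
On the other hand,
$$\frac1{t'}=\frac\epsilon{n+1}\Big(\frac{k+1+C_1}{k+1-x}\Big)^{1/n}=\frac\epsilon{n+1}\Big(1+\frac{C_1+x}{nk}+O(k^{-2})\Big).$$
The constant $C_1$, which records the loss in Lemma 3.1, appears in both expressions with the same coefficient. Taking $C=C_4+1$ and $k_0$ large, we conclude that
$$\operatorname{Arn}_{p_i}v_i<1/t'\qquad(0\le i\le k). \tag{17}$$

*Step 3: uniformity.* A flag close to $W_\bullet$ has the form $gW_\bullet$, where $g$ is unitary for $\|\cdot\|_0$ and close to the identity. For this flag, define $v_i$ using the basis $gs_j$, with the same partition and the same $\theta_i$. By (17) and [DK], the integrals of $e^{-t'v_i}$ over fixed neighborhoods of the $p_i$ remain bounded.

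The flag manifold is compact. Hence there are neighborhoods $U_i$ and a constant $A_0$ with the following property. Every flag has an adapted unit basis, a partition and weights for which $\int_{U_i}e^{-t'v_i}\omega^n\le A_0$ for all $i$.

*Step 4: conclusion.* By monotone approximation and translation invariance, we may assume that $\varphi$ is a Kähler potential with $\sup\varphi=0$. Put $\tilde\varphi=(1-\eta)\varphi$. Apply Step 3 to the flag spanned by eigenvectors of $\|\cdot\|^2_{\tilde\varphi}$, taken in increasing order of eigenvalue. Then $\|s_j\|^2_{\tilde\varphi}\le e_j(\tilde\varphi)$.

Write $lv_i=\sum_ja_{ij}\log|s_j|^2$. The coefficients are nonnegative and satisfy $\sum_ja_{ij}=1$ and $\sum_ih_ia_{ij}=1$. Two applications of Hölder's inequality give
$$\begin{aligned}\log\|e^{-\tilde\varphi}\|_{L^{t''}(U_i)}&\le\log\|e^{v_i-\tilde\varphi}\|_{L^l(M)}+\log\|e^{-v_i}\|_{L^{t'}(U_i)}\\&\le\frac1l\sum_ja_{ij}\log e_j(\tilde\varphi)+\frac{\log A_0}{t'}.\end{aligned}$$
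Average over $i$ with the weights $h_i/h$ and use Proposition 4.1. For at least one $i$ we get
$$\log\int_{U_i}e^{-(1-\eta)t''\varphi}\omega^n\le-t''E(\varphi)+O(1).$$
Finally, interpolate between the exponents $\alpha$ and $(1-\eta)t''$ by Hölder's inequality. Since $-E(\varphi)\ge0$, condition (12) yields (3). ∎

## 5 Existence beyond the properness range

We prove Theorems 1.3 and 1.4. It suffices to solve (4) for almost every $t$ in a compact interval $[t_0,t_1]$ on which (2) and $k<(2-\beta(t))N(t)$ hold.

Let $\mathcal U$ be given by Theorem 1.5 for $t_1$, and fix $(p_1,\dots,p_k)\in\mathcal U$. Choose disjoint balls $B_i$, with coordinates $z^{(i)}$ centered at $p_i$, such that $\prod B_i\subset\mathcal U$. Let $\chi_i\geq0$ be a cut-off function supported in $B_i$ and equal to one near $p_i$. For a probability measure $\mu$, put
$$\Xi(\mu)=\Big(\int\chi_iz^{(i)}\,\mu,\ \int\chi_i\,\mu-\frac1{k+1}\Big)_{1\le i\le k}\in(\mathbb C^n\times\mathbb R)^k .$$

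**Lemma 5.1.** *The map $\Xi$ has no zero on $\mathcal B_k$, and $\Xi/|\Xi|:\mathcal B_k\to S^{(2n+1)k-1}$ is not null-homotopic.*

*Proof.* Suppose that $\sigma\in\mathcal B_k$ and that every component of $\Xi(\sigma)$ equals $(0,c)$, with the same $c\ge0$. Then $\sigma$ has exactly one atom in each $B_i$. This atom must be at $p_i$, and all the masses must be equal. So $\sigma=\frac1k\sum\delta_{p_i}$ and $c>0$. In particular $\Xi$ has no zero on $\mathcal B_k$.

Near this point, $\Xi$ sends $\sum m_i\delta_{z_i}$ to $(m_iz_i,\,m_i-\frac1{k+1})_i$. This is a local homeomorphism onto an affine hyperplane that misses the origin. Thus one value of $\Xi/|\Xi|$ has a single preimage, at which the map is a local homeomorphism.

Embed $M$ as a real algebraic set. Moments of degree at most $2k$ then identify $\mathcal B_k$ with a compact semialgebraic set. The complement of $\mathcal B_{k-1}$ is a manifold of dimension $(2n+1)k-1$, and $\mathcal B_{k-1}$ has codimension $2n+1\ge2$. The top simplices of a compatible triangulation therefore form a cycle modulo two. On this cycle the map has degree one. ∎

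**Lemma 5.2.** *There is $c_*\in\mathbb R$ such that $F_{t_1}(u)\ge c_*$ whenever $\Xi(\mu_{t_1}(u))=0$.*

*Proof.* Let $\mu$ be any probability measure with $\Xi(\mu)=0$. Its support meets each $B_i$, and by Lemma 5.1 it has more than $k$ points. So it contains a configuration to which Theorem 1.5 applies. The resulting open sets $U_0,\dots,U_k$ have mass bounded below for all measures weakly close to $\mu$.

The zero set of $\Xi$ is weakly compact, so finitely many such systems of open sets suffice. If $\Xi(\mu_{t_1}(u))=0$, then for one of these systems
$$\log\int_Me^{-t_1(u-\psi)}\nu\le\min_i\log\int_{U_i}e^{-t_1P(u)}\omega^n+O(1)\le-t_1E(P(u))+O(1).$$
Here we used $P(u)\le u$ and the boundedness of the density of $e^{t_1\psi}\nu$. ∎

By Lemma 2.3, we may fix $\rho$ such that, for all $\sigma\in\mathcal B_k$ and $t\in[t_0,t_1]$,
$$F_t(u_{\sigma,t})\le c_*-1,\qquad |\Xi(\mu_{t_1}(u_{\sigma,t_1}))-\Xi(\sigma)|<|\Xi(\sigma)|. \tag{18}$$
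Put $g_0(\sigma)=\mu_{t_0}(u_{\sigma,t_0})$. Let $\Gamma$ be the set of continuous extensions of $g_0$ to maps from the cone over $\mathcal B_k$ into $\mathcal P$. It is nonempty because $\mathcal P$ is convex. Define
$$c(t)=\inf_{g\in\Gamma}\ \max\,\mathcal M_t\circ g .$$
Both $\mathcal M_t$ and $c(t)$ are nonincreasing in $t$. By (6) and (18), $\mathcal M_t\circ g_0\le c_*-1$ for all $t\in[t_0,t_1]$.

**Lemma 5.3.** *We have $c(t)\ge c_*$ on $[t_0,t_1]$.*

*Proof.* Given $g\in\Gamma$, consider the map $y\mapsto\varphi_{g(y)}$ from the cone to $C^0(M)$. Attach two collars to the base of the cone. On the first, join $\varphi_{g_0(\sigma)}$ to $u_{\sigma,t_0}$ by a segment. Along this segment, by convexity,
$$F_{t_1}\le F_{t_0}\le G_{t_0}(g_0(\sigma),\cdot)\le c_*-1.$$
On the second collar, follow $u_{\sigma,t}$ from $t_0$ to $t_1$. There too $F_{t_1}\le c_*-1$.

By (18) and Lemma 5.1, the map $\Xi\circ\mu_{t_1}$ vanishes somewhere on the enlarged cone. By Lemma 5.2, we have $F_{t_1}\ge c_*$ at such a point, so the point lies in the original cone. Now (6) gives $\max\mathcal M_{t_1}\circ g\ge c_*$. ∎

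*Proof of Theorems 1.3 and 1.4.* The monotone function $c$ is differentiable almost everywhere. Let $t\in(t_0,t_1)$ be a point of differentiability, and let $s_j$ increase strictly to $t$. There are a constant $A$ and maps $g_j\in\Gamma$ with
$$\max\mathcal M_{s_j}\circ g_j\le c(t)+A(t-s_j). \tag{19}$$

Choose a continuous function $\vartheta:\mathbb R\to[0,1]$ that vanishes on $(-\infty,c(t)-1]$ and equals one on $[c(t),\infty)$. Put
$$\Phi(\mu)=\mu+\vartheta(\mathcal M_t(\mu))\,(\mathcal R_t\mu-\mu).$$
This is a continuous self-map of $\mathcal P$ that fixes the image of $g_0$. Hence $\Phi\circ g_j\in\Gamma$, and some $\mu_j$ in the image of $g_j$ satisfies $\mathcal M_t(\Phi(\mu_j))\ge c(t)$.

Lemma 2.1 gives $\mathcal M_t(\mu_j)\ge c(t)$, and therefore $\Phi(\mu_j)=\mathcal R_t\mu_j$. Using Lemma 2.1 again, together with (19), we find
$$\frac1t\operatorname{Ent}(\mu_j|\mathcal R_t\mu_j)+\Big(\frac1{s_j}-\frac1t\Big)\operatorname{Ent}(\mu_j|\nu)\le\mathcal M_{s_j}(\mu_j)-\mathcal M_t(\mathcal R_t\mu_j)\le A(t-s_j).$$
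So $\operatorname{Ent}(\mu_j|\nu)\le At^2$ and $\operatorname{Ent}(\mu_j|\mathcal R_t\mu_j)\to0$. Lemma 2.2 provides the solution.

Finally, the values of $t$ with $N(t)\in[k,k+1]$ that are not covered by (2) have measure $O(k^{1/n-1-1/n!})$. Summing over $k\le N(T)$ gives the last assertion of Theorem 1.3. ∎

**Remark 5.4.** Theorem 1.3 falls short of Theorem 1.2 in two respects. The monotonicity method loses a null set of parameters, and recovering it would require a compactness theorem for (1) without a lower Ricci bound. Theorem 1.5 loses a short interval below each integer value of $N(t)$. We do not know whether (1) is solvable for every large $t$ with $N(t)\notin\mathbb Z$. By the example following Theorem 1.1, the restriction to large $t$ cannot be dropped.

## Appendix

Here we prove Proposition 3.2. The configuration is a complete intersection in which each point has been replaced by a small complete intersection. Put $e=2n$ and $R=e^2$.

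Let $g=(g_1,\dots,g_n)$ be a general tuple of polynomials of degree $e$ on $\mathbb C^n$. It has $e^n$ simple zeros, and its leading forms define an endomorphism $\bar g$ of $\mathbb P^{n-1}$. Let $X_g$ be the blow-up of $\mathbb P^n$ at the zeros. The morphism
$$\phi_g=[g_1:\dots:g_n]:X_g\to\mathbb P^{n-1}$$
is given by the class $eH-\sum\Theta$. It restricts to an isomorphism on each exceptional divisor, and to $\bar g$ on the hyperplane at infinity.

*Every fiber of $\phi_g$ is an irreducible curve.* We use a theorem of Benoist [Bn]. For an irreducible projective variety of dimension at least two, the hypersurfaces of degree $e$ that do not cut it in an irreducible divisor form a set of codimension at least $e-1$. By induction, the $(n-1)$-tuples of forms that do not define an irreducible curve have codimension at least $e-1>n-1$. The fibers of $\phi_g$ are defined by the hyperplanes in the span of $g$, which form a family of dimension $n-1$. A general $g$ therefore has no bad fiber.

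Call a set *saturated* for a map if it is a union of fibers.

*A very general $e^n$-tuple of degree $e$ endomorphisms of $\mathbb P^{n-1}$ has no common saturated algebraic subset that is nonempty, proper and of pure dimension.* The tuples having such a subset of bounded degree form a constructible set. This set is closed. Indeed, Chow varieties are compact, and saturation passes to limits because the universal endomorphism is an open map.

It thus suffices to give one tuple with no such subset. For independent linear forms $\ell_i$, a set saturated for $[\ell_1^e:\dots:\ell_n^e]$ is invariant under the reflection $\ell_1\mapsto-\ell_1$, since $e$ is even. Every reflection of order two arises in this way. Consider the $n^2\le e^n$ reflections
$$z_j\mapsto-z_j\qquad\text{and}\qquad(z_i,z_j)\mapsto(z_i+z_j,-z_j).$$
They generate a group containing $SL_n(\mathbb Z)$. This group is Zariski dense in $PGL_n$, so it preserves no nonempty proper algebraic subset.

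Now fix a general $g$, with zeros $y_1,\dots,y_{e^n}$, and then very general tuples $g^{(1)},\dots,g^{(e^n)}$. Put
$$\Lambda_\zeta=\{y_i+\zeta a:\ g^{(i)}(a)=0\}.$$
Discard the finitely many $\zeta\neq0$ at which two of these points coincide. Blow up the trivial family $\mathbb P^n\times\{\zeta\}$ at the points $(y_i,0)$, and then along the strict transforms of the sections $y_i+\zeta a$. The resulting total space $\mathcal X$ is smooth. Its central fiber is the union of $X_g$ and the $X_{g^{(i)}}$. The divisor $\Theta_i\subset X_g$ is glued to the hyperplane at infinity of $X_{g^{(i)}}$.

On $\mathcal X$, subtract from $e^2H$ the exceptional divisors of the first kind with coefficient $e$, and those of the second kind with coefficient one. This line bundle has class $\xi$ on the general fiber. It restricts to $\phi_g^*\mathcal O(e)$ on $X_g$, and to $\phi_{g^{(i)}}^*\mathcal O(1)$ on $X_{g^{(i)}}$. It is nef on the central fiber, and hence on a very general fiber.

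Suppose that uncountably many fibers contain a subvariety $Y$ of dimension $j$, with $0<j<n$ and $\xi^j\cdot Y=0$. The relative Chow scheme has countably many components. So there is an irreducible $\mathcal Y\subset\mathcal X$ of dimension $j+1$, dominating the base, all of whose fibers have degree zero. By nefness, each component of the central fiber of $\mathcal Y$ has degree zero.

The sets $\mathcal Y\cap X_g$ and $\mathcal Y\cap X_{g^{(i)}}$ are unions of such components, because $X_g$ and $X_{g^{(i)}}$ are Cartier divisors. A component of degree zero has positive-dimensional fibers over $\mathbb P^{n-1}$. All fibers of $\phi_g$ and $\phi_{g^{(i)}}$ are irreducible curves, so these sets are saturated.

Write $\mathcal Y\cap X_g=\phi_g^{-1}(Z)$. Every fiber of $\phi_{g^{(i)}}$ meets $\Theta_i$, so $Z$ is nonempty. It has pure dimension $j-1<n-1$. Under the isomorphism $\phi_g|_{\Theta_i}$, it corresponds to $\mathcal Y\cap\Theta_i$, which is saturated for $\bar g^{(i)}$. Thus $Z$ is saturated for all the endomorphisms $\bar g^{(i)}\circ(\phi_g|_{\Theta_i})^{-1}$. These form a very general tuple, which is a contradiction.

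Hence for very general $\zeta$, all the integers $\xi^{\dim Y}\cdot Y$ are positive, and we may take $\Lambda=\Lambda_\zeta$. ∎
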